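# Perfect privacy is free, but zero error is not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a general method for turning approximate privacy into perfect privacy. For every access structure, perfect secret sharing has the same optimal information ratio as secret sharing that leaks a vanishing fraction of the secret. With known results, this disproves the duality conjecture for the information ratio and shows that it is undecidable whether the ratio equals 1. For one-bit secrets, every statistical scheme can be made perfect with polynomial overhead in share size. In private index coding, deterministic perfect codes achieve the whole asymptotic rate region. In contrast, we exhibit a network with independent sources whose zero-error capacity region is strictly smaller than its vanishing-error region.

## 1. Background and results

Narayanan et al. [1] define private index codes in two ways: with vanishing error and leakage, and with none. Their constructions are perfect and their converses asymptotic. They leave open whether encoder randomness helps perfect codes. Behind this lies a basic question of information-theoretic cryptography: does perfect security cost more than approximate security?

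Alphabets are finite and logarithms are binary.

### Secret sharing

An *access structure* $\Gamma$ is an upward-closed family of *authorized* subsets of $[k]$, with $[k]\in\Gamma$ and $\emptyset\notin\Gamma$. A scheme assigns to each secret in $\mathcal Y_0$ a distribution of shares on $\mathcal Y_1\times\dots\times\mathcal Y_k$. It is *perfect* if the shares of every authorized set determine the secret, and the law of the shares of every other set does not depend on the secret. The *information ratio* $\sigma(\Gamma)$ is the infimum of $\max_i\log|\mathcal Y_i|/\log|\mathcal Y_0|$ over perfect schemes.

A set function $h$ is *almost entropic* if it is a limit of functions $T\mapsto\lambda H(Y_T)$ with $\lambda>0$. Such a function is monotone and submodular. On $\{0,\dots,k\}$, it *realizes* $\Gamma$ if
$$h(A\cup 0)=h(A)\quad(A\in\Gamma),\qquad h(B\cup 0)=h(B)+1\quad(B\notin\Gamma).$$
Let $\bar\sigma(\Gamma)$ be the minimum of $\max_{i\ge1}h(i)$ over almost entropic $h$ realizing $\Gamma$. This is the best ratio when the leaked and the missing information may each be a vanishing fraction of the secret. Clearly $\bar\sigma\le\sigma$.

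Kaced [2] showed that the missing information can be eliminated, and asked whether leakage helps. Csirmaz [3] also asked whether leakage can be removed, and expected that it cannot. Jafari and Khazaei [4] showed that the standard imperfect notions all give the same ratio, and that for *linear* schemes they agree with the perfect notion. Results for general statistical schemes, such as [5], were not known to transfer to perfect schemes.

**Theorem 1.** If an almost entropic $h$ realizes $\Gamma$, then there is a sequence of perfect schemes for $\Gamma$ with $\log|\mathcal Y_i|/\log|\mathcal Y_0|\to h(i)$ for all $i$. In particular, $\sigma(\Gamma)=\bar\sigma(\Gamma)$.

The dual of $\Gamma$ is $\Gamma^\perp=\{A:[k]\setminus A\notin\Gamma\}$. The long-standing duality conjecture says that $\sigma(\Gamma)=\sigma(\Gamma^\perp)$ [3, Conjecture 1]. It had been refuted only for $\bar\sigma$.

**Corollary 2.**

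1. Some access structure on 174 parties has $\sigma(\Gamma)=1<\sigma(\Gamma^\perp)$.
2. It is undecidable whether a given $\Gamma$ has $\sigma(\Gamma)=1$.

Theorem 1 concerns long secrets. For short secrets, Beimel and Ishai [6] and Vaikuntanathan and Vasudevan [7] constructed statistical schemes with polynomial-size shares for structures arising from number theory and zero knowledge. To my knowledge, no general conversion to perfect schemes with polynomial overhead was known.

**Theorem 3.** Let $\Gamma$ have $k\ge2$ parties. Suppose a uniform bit can be shared with $\ell$-bit shares so that

- each authorized set recovers it with error probability at most $1/10$, and
- for each unauthorized set, the laws of its shares under the two secrets are within total variation distance $1/10$.

Then $\Gamma$ has a perfect scheme for one bit with shares of $O(\ell k^4\log k)$ bits.

### Private index coding

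In the model of [1] there are $N\ge2$ users and uniform messages $X_i\in\mathbb F^n$. User $i$ knows $X_{S_i}$ and wants $X_i$. Each nonempty proper subset $b$ of users shares a uniform key $K_b$ with the server. All messages and keys are independent. The server broadcasts a deterministic function $M$ of them. Put
$$V_i=(M,X_{S_i},(K_b)_{b\ni i}),\qquad O_i=[N]\setminus(S_i\cup i).$$
The rates $(R,(R_b)_b)$ are the lengths of $M$ and of the keys, divided by the message length.

Let $\mathcal R$ be the closure of the rates achievable with vanishing decoding error and $I(X_{O_i};V_i)=o(n)$ for all $i$. Let $\mathcal R_0$ be the closure of the rates of *perfect* codes, for which error and leakage are zero. It is shown in [1] that $\mathcal R_0=\mathcal R$ for $N\le3$, and that randomness does not enlarge $\mathcal R$.

**Theorem 4.** For every instance, $\mathcal R_0=\mathcal R$. Consequently, randomness does not enlarge the rate region of perfect codes.

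### Network coding

Zero-error and vanishing-error capacities agree for co-located sources [10] and for index coding [11]. Langberg and Effros [11] asked whether they agree for all networks with independent sources.

**Theorem 5.** There is an acyclic network with five independent sources whose zero-error capacity region is strictly smaller than its vanishing-error capacity region. Moreover, adding one edge that carries eight bits in total, whatever the block length, can strictly enlarge a zero-error capacity region.

The second assertion disproves the zero-error vanishing-edge-removal statement of [12] for directed networks.

## 2. The correction lemma

This lemma is the main new tool.

For a real function $f$ on $\prod_{i\in E}\mathcal Y_i$, write $f_S$ for its marginal on $S\subseteq E$. Inequalities between functions are pointwise. Call $f$ *$D$-integral* if $Df$ is integer-valued.

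Fix integers $m>k\ge|E|\ge1$. We use arrays with rows indexed by $E$ and $m$ columns. The law $p^{\otimes m}$ has independent columns with law $p$. Add a new symbol $\bot$, the *blank*, to each alphabet.

Let $\Lambda$ be the following channel on arrays with at most $k$ blanks per row:

> Independently in each row, blank out further uniformly random positions until the row has exactly $k$ blanks.

Extend $\Lambda$ linearly to signed measures. Since it acts on rows separately, it commutes with taking the marginal on a set of rows. Its output alphabet $\mathcal Y_i'$ in row $i$ consists of the words with exactly $k$ blanks. Put
$$\kappa=2\cdot3^{k+1}m^{k^2+1}.$$

**Lemma 6.** Let $\mathcal U$ be a nonempty downward-closed family of subsets of $E$. Let $(q_S)_{S\in\mathcal U}$ be probability distributions with $(q_S)_R=q_R$ for $R\subseteq S$. Let $p$ be a distribution on $\prod_i\mathcal Y_i$, and let $0\le\eta\le1/(2\kappa)$. Suppose that for each $S\in\mathcal U$ there is a distribution $p^S$ with
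$$(p^S)_S=q_S,\qquad |p^S-p|\le\eta p.$$
Then there is a probability distribution $P$ on $\prod_i\mathcal Y_i'$ such that:

- **(a)** $P_S=\Lambda q_S^{\otimes m}$ for all $S\in\mathcal U$.
- **(b)** $|P-\Lambda p^{\otimes m}|\le\kappa\eta\,\Lambda p^{\otimes m}$.
- **(c)** If every $p^S$ is $D$-integral, then $P$ is $c_{k,m}D^m$-integral, where the integer $c_{k,m}$ depends only on $k,m$.

The hypothesis holds whenever $|q_S-p_S|\le\eta p_S$ for all $S\in\mathcal U$. In that case take $p^S(y)=p(y)q_S(y_S)/p_S(y_S)$ on the support of $p$.

*Proof.* We first build a signed measure with exactly the required marginals. We then show that $\Lambda$ makes it nonnegative.

**Inclusion–exclusion.** For a signed measure $g$ on the coordinates in $R$, define a signed measure on one column by
$$\Delta_Rg=\sum_{J\subseteq R}(-1)^{|R\setminus J|}\,g_J\otimes\bot^{E\setminus J},$$
where $\bot^{E\setminus J}$ is the point mass on blanks. This is a form of the Hoeffding decomposition. It has two properties:
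$$(\Delta_Rg)_B=0\quad\text{if }R\not\subseteq B,\tag{1}$$
$$\sum_{R\subseteq B}(\Delta_Rg_R)_B=g\quad\text{for }g\text{ on the coordinates in }B.\tag{2}$$
For (1), take $i\in R\setminus B$ and cancel the terms $J$ and $J\cup i$. For (2), the coefficient of the term $J$ is $\sum_{J\subseteq R\subseteq B}(-1)^{|R\setminus J|}$, which vanishes unless $J=B$.

**A signed solution.** For $S\subsetneq S'$ in $\mathcal U$, put
$$w(S,S')=\sum_{R:\ S\cup R=S'}\Delta_R\big(q_R-(p^S)_R\big),$$
and put $w(S,S)=p^S$. Define
$$\nu=\sum_{\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq S_m\in\mathcal U}w(S_0,S_1)\otimes\dots\otimes w(S_{m-1},S_m).$$

Fix $B\in\mathcal U$ and $S\subseteq B$. By (1), $w(S,S')_B=0$ if $S'\not\subseteq B$. So only chains contained in $B$ contribute to $\nu_B$.

Now apply (2) to $g=q_B-(p^S)_B$. Since $g_R=0$ for $R\subseteq S$, we get
$$\sum_{S':\ S\subseteq S'\subseteq B}w(S,S')_B=(p^S)_B+g=q_B.$$
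The right side does not depend on $S$. Summing over $S_m$, then $S_{m-1}$, and so on, gives
$$\nu_B=q_B^{\otimes m}.$$
The case $B=\emptyset$ shows that $\nu$ has total mass 1.

A chain has at most $k$ strict steps, and blanks occur only in those columns. So $P=\Lambda\nu$ is defined, has total mass 1, and satisfies (a).

If all $p^S$ are $D$-integral, so are all $q_S$ and $w(S,S')$. Then $\nu$ is $D^m$-integral. The transition probabilities of $\Lambda$ have a common denominator depending only on $k,m$. This gives (c).

**Positivity.** Put $U=\Lambda p^{\otimes m}$. This is the law of a sample of $p^{\otimes m}$ blanked according to an independent pattern. The pattern is uniform among at most $m^{k^2}$ possibilities. Suppose $\rho$ is the law of a sample of $p^{\otimes m}$ blanked according to *any* independent random pattern with at most $k$ blanks per row. Then $\Lambda\rho$ is a mixture over the same patterns as $U$, so
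$$\Lambda\rho\le m^{k^2}U.\tag{3}$$

For $R,S\in\mathcal U$ we have $|q_R-(p^S)_R|=|(p^R-p^S)_R|\le2\eta p_R$. Hence, for every $S\in\mathcal U$,
$$\sum_{S'\supsetneq S}|w(S,S')|\le2\cdot3^k\eta\,\pi,\qquad\text{where }\ \pi=3^{-|E|}\sum_{J\subseteq R\subseteq E}p_J\otimes\bot^{E\setminus J}.$$
Also $w(S,S)\le(1+\eta)p$.

Consider the chains whose strict steps form a given set $F\subseteq[m]$, with $1\le|F|\le k$. Summing from the last column backwards, the absolute values of their terms total at most
$$(1+\eta)^{m-|F|}(2\cdot3^k\eta)^{|F|}\rho_F.$$
Here $\rho_F$ is the product law with $\pi$ in the columns of $F$ and $p$ elsewhere. Inequality (3) applies to $\rho_F$.

The constant chain contributes $(p^\emptyset)^{\otimes m}$, which differs from $p^{\otimes m}$ by at most $((1+\eta)^m-1)p^{\otimes m}$. Adding all contributions,
$$|P-U|\le m^{k^2}\big((1+\eta+2\cdot3^k\eta)^m-1\big)U\le\kappa\eta U.$$
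The last step uses $(1+x)^m-1\le2mx$ for $0\le mx\le1$. This proves (b), and $P\ge U/2\ge0$. ∎

## 3. Short secrets: proof of Theorem 3

We may assume $\ell\le2^k$, since sharing the bit additively within each authorized set is a perfect scheme with shares of at most $2^k$ bits. Put $m=k^2+1$ and $t=\lceil c\,k^2\log k\rceil$, where $c$ is a sufficiently large absolute constant.

Share $t$ independent uniform bits $s=(s_1,\dots,s_t)$ independently. Let $y$ denote all the shares and $\mu$ the law of $(s,y)$.

**Step 1: discard bad outcomes.** Call $(s,y)$ *good* if:

- each authorized set decodes a string within Hamming distance $0.11t$ of $s$;
- $\mu(s\mid y_B)\le2^{-0.85t}$ for each unauthorized $B$.

For one authorized set, the first condition fails with probability at most $e^{-t/5000}$, by Hoeffding's inequality.

For the second, consider a single sharing and let $\beta=|\Pr(s_1=0\mid y_B)-\Pr(s_1=1\mid y_B)|$. Then $\mathbb E\beta$ is the total variation distance in the hypothesis. By independence,
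$$\mathbb E\big[2^t\mu(s\mid y_B)\big]=(1+\mathbb E\beta^2)^t\le1.1^t<2^{0.14t}.$$
By Markov's inequality, the condition fails for $B$ with probability at most $2^{-0.01t}$. A union bound over the $2^k$ sets shows that good outcomes have mass at least $1/2$.

**Step 2: make decoding certain.** Hamming balls of radius $0.22t$ have at most $2^{0.77t}$ points. So we can greedily colour $\{0,1\}^t$ with at most $2^{0.77t}$ colours such that distinct strings within distance $0.22t$ get different colours. For some colour, the set $G$ of good outcomes with $s$ of that colour has $\mu(G)\ge2^{-0.77t-1}$. On $G$, the shares of every authorized set determine $s$.

**Step 3: prune.** Suppose some unauthorized $B$ and view $v$ satisfy
$$0<\mu(G\cap\{y_B=v\})<2^{-0.78t}\mu(y_B=v).$$
Delete $\{y_B=v\}$ from $G$, and repeat while possible. Each pair $(B,v)$ is used at most once, so the deleted mass is at most $2^{k-0.78t}$. Thus $G$ keeps positive mass.

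Let $\mu'$ be $\mu$ conditioned on the final $G$. Every unauthorized view of positive probability satisfies
$$\max_s\mu'(s\mid y_B=v)\le2^{-0.85t}/2^{-0.78t}=2^{-0.07t}.$$

**Step 4: hash.** Choose a uniformly random function $\varphi:\{0,1\}^t\to\{0,1\}$, and put $\gamma=2^{-0.03t}$. For a fixed unauthorized view, Hoeffding's inequality gives
$$\big|\mu'(\varphi(s)=1\mid y_B=v)-\tfrac12\big|\le\gamma\tag{4}$$
except with probability $2\exp(-2\cdot2^{0.01t})$. There are at most $2^{k+k\ell t}$ pairs $(B,v)$, and $\ell\le2^k$. So some $\varphi$ satisfies (4) for all of them, including $B=\emptyset$.

**Step 5: correct.** Let $q$ be the law of $y$ under $\mu'$, and let $p^{(u)}$ be its law given $\varphi(s)=u$. By (4) and Bayes' rule,
$$|q_B-p^{(u)}_B|\le5\gamma\,p^{(u)}_B$$
for all unauthorized $B$. Since $\log\kappa=O(k^2\log k)$, we have $5\gamma\le1/(2\kappa)$.

Apply Lemma 6 to $p^{(u)}$, with $\mathcal U$ the family of unauthorized sets, to obtain $P^{(u)}$. To share the bit $u$, sample an array from $P^{(u)}$ and give row $i$ to party $i$.

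By (a), an unauthorized $B$ sees the law $\Lambda q_B^{\otimes m}$ for both values of $u$. By (b), the array is a blanked version of one whose columns all lie in the support of $p^{(u)}$. It has $k^2<m$ blanks. An authorized set therefore finds a column in which none of its entries is blank, and that column determines $u$. Shares have at most $m(\ell t+1)=O(\ell k^4\log k)$ bits. ∎

## 4. Exact independence for almost entropic functions

Fix an almost entropic $h$ on a set $E$, and let $k=|E|$. Call $(i,B)$ *free* if $i\notin B$ and $h(B\cup i)=h(B)+h(i)$. Every pair $(i,\emptyset)$ is free. By submodularity, a free pair stays free when $B$ shrinks.

We work with sequences of pairs $(p,n)$, where $n\to\infty$ is a real scale and $p$ is a distribution on $\prod_{i\in E}\mathcal Y_i$. The alphabets vary along the sequence, and all asymptotic estimates are uniform over points. Write $f\sim g$ for $|f-g|\le o(1)\,g$. Let $u_i$ be the uniform distribution on $\mathcal Y_i$.

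Call the sequence *flat* if, for every $T\subseteq E$,
$$p_T(y)=2^{-nh(T)+o(n)}\quad\text{throughout the support of }p_T.$$

**Theorem 7.** There is a flat sequence such that:

- **(i)** $p_{B\cup i}=p_B\otimes u_i$ exactly, for every free pair $(i,B)$.
- **(ii)** $p$ is $D$-integral for an integer $D=2^{nh(E)+o(n)}$.

Part (ii) is needed only for the deterministic encoders of Theorem 4.

*Proof.* Call a distribution on the coordinates in $T$ *coarse* if it is $c\,2^{\lfloor nh(T)\rfloor}$-integral for some positive integer $c=2^{o(n)}$. For a downward-closed family $\mathcal U$, consider three properties:

- **(I1)** The sequence is flat.
- **(I2)** $p_{B\cup i}\sim p_B\otimes u_i$ for all free pairs, with equality when $B\cup i\in\mathcal U$.
- **(I3)** All $u_i$, and all $p_S$ with $S\in\mathcal U$, are coarse.

We establish these for $\mathcal U=\{\emptyset\}$ and then add sets one at a time. The case $\mathcal U=2^E$ is the theorem.

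**Step 1: a flat sequence.** We use types, as in [16]. Let $Y$ have rational probabilities. Take the uniform distribution on sequences of length $L$ whose empirical distribution is exactly the law of $Y$. By symmetry, its $T$-marginal is uniform on a type class, of size $2^{LH(Y_T)+o(L)}$. Approximating $h$ and diagonalizing gives a flat sequence. Delete unused symbols, so that $|\mathcal Y_i|=2^{O(n)}$.

**Step 2: the base case.** Choose $a=o(n)$ with $a\ge\sqrt n$ that bounds all exponent errors in the flatness condition. Put
$$N_i=2^{\max(0,\lfloor nh(i)-4a\rfloor)},$$
and choose uniformly random functions $\varphi_i:\mathcal Y_i\to[N_i]$.

Suppose $(i,B)$ is free and $N_i>1$. Every conditional probability $p(y_i\mid y_B)$ is at most $2^{-nh(i)+2a}\le2^{-2a}/N_i$. For fixed $y_B$ and $j$, the Chernoff bound gives
$$\Pr(\varphi_i(Y_i)=j\mid y_B)=(1\pm2^{-a/2})/N_i$$
except with probability $2\exp(-2^a/3)$. For $N_i=1$ the estimate is trivial. There are $2^{O(n)}$ such conditions, so we can fix functions satisfying all of them.

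Replace each $Y_i$ by $\varphi_i(Y_i)$. Then (I2) and (I3) hold for $\mathcal U=\{\emptyset\}$. Each fibre of $\varphi_i$ has probability at most $2/N_i$, so it contains at most $2^{5a+2}$ symbols. Hence flatness is preserved.

**Step 3: repetition preserves the properties.** Replace $(p,n)$ by $(\Lambda p^{\otimes m},mn)$, with $m\to\infty$ slowly. Here and below, "slowly" means that $\log c_{k,m}=o(n)$, and that $\kappa\eta\to0$ for each of the finitely many relative errors $\eta=o(1)$ in use.

All but at most $k^2$ columns have no blank. So every point in the support of the new $T$-marginal has log-probability
$$-mn\,h(T)+m\cdot o(n)+O(n)+O(\log m)=-mn\,h(T)+o(mn).$$
This gives (I1).

The operation maps $u_i$ to the uniform distribution on $\mathcal Y_i'$. It preserves independence between sets of rows, and it preserves $\sim$ because $m$ grows slowly. This gives (I2).

It maps $D$-integral distributions to $c_{k,m}D^m$-integral ones. Since $m\lfloor nh(T)\rfloor\le\lfloor mnh(T)\rfloor$, it preserves coarseness. This gives (I3).

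**Step 4: a target for the next marginal.** Assume (I1)–(I3) for $\mathcal U$, and let $T$ be a minimal set outside $\mathcal U$. We construct a distribution $q_T$ such that:

- $q_T$ is coarse and $q_T\sim p_T$;
- $(q_T)_S=p_S$ for every $S\subsetneq T$;
- $q_T=p_{T\setminus i}\otimes u_i$ whenever $i\in T$ and $(i,T\setminus i)$ is free.

*Case 1: some such $i$ exists.* Put $q_T=p_{T\setminus i}\otimes u_i$. It is coarse because $h(T)=h(T\setminus i)+h(i)$, and $q_T\sim p_T$ by (I2).

Let $S\subsetneq T$. If $i\notin S$, its $S$-marginal is $p_S$. If $i\in S$, its $S$-marginal is $p_{S\setminus i}\otimes u_i$, which equals $p_S$ by (I2). If $(j,T\setminus j)$ is also free, then by (I2) both definitions of $q_T$ give $p_{T\setminus\{i,j\}}\otimes u_i\otimes u_j$.

*Case 2: no such $i$ exists.* Choose $D=c\,2^{\lfloor nh(T)\rfloor}$, with $c=2^{o(n)}$, so that every $p_S$ with $S\subsetneq T$ is $D$-integral. This is possible by (I3) and monotonicity of $h$. By flatness, we may enlarge $c$ so that $Dp_T\to\infty$ uniformly on the support of $p_T$.

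Fix $S\subsetneq T$. For each $y_S$, the numbers $Dp_T(y)$ with $y$ extending $y_S$ sum to the integer $Dp_S(y_S)$. Round each to its floor or ceiling while preserving this sum, and divide by $D$. The result is a $D$-integral distribution $p^S\sim p_T$ whose $S$-marginal is $p_S$.

Apply Lemma 6 on the index set $T$, to the distribution $p_T$ and the family of proper subsets of $T$, with targets $p_S$. We obtain $Q\sim\Lambda p_T^{\otimes m}$ with proper marginals $\Lambda p_S^{\otimes m}$. By (c), $Q$ is coarse at scale $mn$. Replace $(p,n)$ as in Step 3, with this same $m$, and take $q_T=Q$.

**Step 5: install the target.** Put $q_S=p_S$ for $S\in\mathcal U$. Together with $q_T$, these form a consistent family on $\mathcal U\cup\{T\}$, with $q_S\sim p_S$ throughout. Apply Lemma 6 on $E$, with a new slowly growing $m$. It gives
$$P\sim\Lambda p^{\otimes m},\qquad P_S=\Lambda q_S^{\otimes m}\quad(S\in\mathcal U\cup\{T\}).$$
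By Step 3, the first relation gives (I1) and the approximate part of (I2) at scale $mn$. The second gives the equalities in (I2) and the coarseness of each $P_S$. The new $u_i$ are coarse by Step 3. So $(P,mn)$ satisfies (I1)–(I3) for $\mathcal U\cup\{T\}$. ∎

We will use one consequence of flatness. If $h(A\cup i)=h(A)$, then
$$\text{each value of }Y_A\text{ is compatible with at most }2^{o(n)}\text{ values of }Y_i.\tag{5}$$
Indeed, the number of compatible values is at most $\max p_A$ divided by the least positive value of $p_{A\cup i}$.

## 5. Long secrets

**Proof of Theorem 1.** Apply Theorem 7 to $h$. Each $Y_i$ is uniform on $2^{nh(i)+o(n)}$ values, and $h(0)=1$. For every unauthorized $B$, the pair $(0,B)$ is free, so $Y_0$ is exactly independent of $Y_B$.

Given the secret $Y_0$, sample the shares from their conditional law. By (5), the shares of an authorized set $A$ confine the secret to a list of size at most $L=2^{o(n)}$. Let $j_A\in\mathbb Z_L$ be its position in that list. Share $j_A$ additively among the members of $A$, using fresh randomness for each $A$.

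Every authorized set now recovers the secret with certainty. An unauthorized set misses a member of every authorized $A$, so its additional values are uniform and independent of $(Y_0,\dots,Y_k)$. Each share grows by at most $2^k\log L=o(n)$ bits. ∎

The entropy-based definition of the perfect ratio, used in [3], lies between $\bar\sigma$ and $\sigma$. It therefore has the same value.

**Proof of Corollary 2.** Building on Kaced [8], Csirmaz [3] constructs $\Gamma$ on 174 parties with $\bar\sigma(\Gamma)=1<\bar\sigma(\Gamma^\perp)$. Theorem 1 gives part 1.

For part 2, Yashfe [9] proves that it is undecidable whether the rank function of a finite matroid is almost entropic. Restrictions and direct sums preserve this property. So it suffices to consider connected matroids with at least two elements.

Name one element $0$. The rank function $r$ realizes an access structure $\Gamma$. Every polymatroid $h$ realizing this $\Gamma$ has $h(i)\ge1$ for all $i$, and equality for all $i$ forces $h=r$. The last fact is the Blakley–Kabatianski theorem; see [3, Sections 2.2 and 3] for both. Thus $r$ is almost entropic if and only if $\bar\sigma(\Gamma)=1$, that is, if and only if $\sigma(\Gamma)=1$. ∎

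## 6. Private index coding: proof of Theorem 4

Clearly $\mathcal R_0\subseteq\mathcal R$. Conversely, take a sequence of codes achieving $(R,(R_b))$. Divide the joint entropies of the messages, keys and broadcast by the message length, and pass to a convergent subsequence. The limit $h$ is almost entropic, with $h(X_i)=1$, $h(K_b)=R_b$ and $h(M)\le R$. Determinism, independence, Fano's inequality and privacy give
$$h(X,K,M)=h(X,K)=N+\sum_bR_b,$$
$$h(V_i,X_i)=h(V_i),\qquad h(V_i,X_i,X_{O_i})=h(V_i,X_i)+|O_i|.$$
Adding the messages and keys one at a time therefore produces a chain of free pairs. So does adding the members of $X_{O_i}$ one at a time to $(V_i,X_i)$.

Apply Theorem 7, keeping the same names for the new variables. The messages and keys are exactly uniform and mutually independent. Also, $X_{O_i}$ is exactly independent of $(V_i,X_i)$.

The pair $(X,K)$ is uniform on $Q=2^{nh(X,K)+o(n)}$ values. By (ii), $L_0=D/Q$ is an integer of size $2^{o(n)}$, and all conditional probabilities of $M$ given $(X,K)$ are multiples of $1/L_0$.

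Choose a multiple $L=2^{o(n)}$ of $L_0$ that also bounds the list size in (5) for $X_i$ given $V_i$, for every $i$. We can then write
$$M=\phi(X,K,W),$$
with $\phi$ deterministic and $W$ uniform on $\mathbb Z_L$, independent of $(X,K)$. Let $j_i\in\mathbb Z_L$ be the position of $X_i$ in the list determined by $V_i$.

Append two fresh independent uniform values $W_i,Z_i\in\mathbb Z_L$ to the key $K_{\{i\}}$. The server sets $W=\sum_iW_i$ and broadcasts
$$\big(M,\ j_1+Z_1,\dots,j_N+Z_N\big).$$
This encoder is deterministic. User $i$ recovers $j_i$, and hence $X_i$, with certainty.

Since $N\ge2$, the values $W_i$, $Z_i$ and $(j_l+Z_l)_{l\ne i}$ are jointly independent of $(X,K,M)$. Also, $j_i$ is a function of $(V_i,X_i)$. So user $i$'s whole view, together with $X_i$, is independent of $X_{O_i}$.

Finally, restrict every message to a subset of size $|\mathbb F|^{n'}$, with $n'$ as large as possible. Then $n'\log|\mathbb F|=n+o(n)$. This conditions on a product event in the messages, so it preserves perfect privacy and the law of the keys. The rates tend to $(h(M),(R_b))$, and padding the broadcast gives $(R,(R_b))$.

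Randomized perfect codes have rates in $\mathcal R$ by [1, Section VII], which gives the last assertion. ∎

## 7. Networks: proof of Theorem 5

The construction uses the line-and-parabola distribution of Kaced and Romashchenko [13], and a support-based entropy inequality from [13, 14]. Auxiliary sources enforce entropy constraints, as in Chan and Grant [15].

The independent uniform sources are $C,S,S',K,K'$. Source $C$ has rate $R$, and the other four have rate $r$. There are six bottleneck edges.

| Edge | Computed from | Capacity (bits) |
|---|---|---|
| $a$ | $C,S$ | 8 |
| $a'$ | $C,S'$ | 8 |
| $z$ | $a,K$ | 8 |
| $z'$ | $a',K'$ | 8 |
| $d$ | $C,S,S'$ | 16 |
| $e$ | $S,S'$ | 15.1 |

All other edges have ample capacity and deliver the listed inputs. There are eight receivers.

| Receiver | Sees | Wants |
|---|---|---|
| 1 | $a,a',S,S'$ | $C$ |
| 2 | $d,e$ | $C$ |
| 3 | $d,C,S$ | $S'$ |
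| 4 | $z,d,S$ | $K$ |
| 5 | $z,K,a',S,S'$ | $C$ |

Receivers 3′, 4′ and 5′ are obtained by exchanging primed and unprimed versions of $S,K,a,z$.

**Vanishing error achieves $r=8$, $R=15.87$.** In each of $n$ coordinates, let $S,S',K,K'\in\mathbb F_{256}$, and let $C$ be a polynomial of degree at most 1 over this field. Send
$$a=C(S),\quad a'=C(S'),\quad z=a+K,\quad z'=a'+K',$$
$$d(x)=C(x)+(x-S)(x-S'),\qquad e=\text{the multiset }\{S,S'\}.$$
The monic quadratic $d$ takes $2^{16}$ values. The multiset $e$ takes $256\cdot257/2<2^{15.1}$ values.

Receiver 2 subtracts $(x-S)(x-S')$ from $d$. Receiver 3 divides $d-C$ by $x-S$. Receiver 4 uses $a=d(S)$. Receivers 1 and 5 interpolate $C$ in every coordinate where $S\ne S'$, and they know which coordinates fail. The primed receivers are symmetric.

Encode the source $C$ with a length-$n$ code over $2^{16}$ symbols of minimum distance greater than $n/200$. The Gilbert–Varshamov bound gives such codes of rate
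$$16-16/200-H_2(1/200)>15.87,$$
where $H_2$ is binary entropy. The fraction of failed coordinates tends to $1/256$ in probability, so the error probability vanishes.

**Zero error forces $R+r\le23.775$.** Take any zero-error code, and divide all entropies by its block length. Put $A=(a,S)$ and $A'=(a',S')$. We claim
$$H(C\mid A,d)+H(C\mid A',d)\le H(C\mid d).\tag{6}$$

Resample $A$ and $A'$ conditionally independently given $(C,d)$. This changes no term of (6). The resulting triple $(C,S,S')$ is a legal source input. On that input the encoders produce exactly the resampled $a$ and $a'$, because $a$ depends only on $(C,S)$ and $a'$ only on $(C,S')$. Receiver 1 is correct on *every* input, so $(A,A')$ still determines $C$. Conditional independence now gives
$$H(C\mid d)=I(C;A,A'\mid d)\le I(C;A\mid d)+I(C;A'\mid d),$$
which is (6).

Return to the original distribution. Receiver 5 gives $R\le H(z\mid K,S)+8$. Since $z$ is a function of $(a,K)$,
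$$H(a\mid z,K,S)=H(a\mid K,S)-H(z\mid K,S)\le16-R.$$
Receiver 4 gives $I(K;z\mid d,S)=r$, so $H(z\mid d,S,K)\le8-r$. Since $K$ is independent of $(a,d,S)$,
$$H(a\mid d,S)=H(a\mid d,S,K)\le(8-r)+(16-R).$$
Receiver 3 gives $H(C,d,S)=R+2r$, so $H(C\mid d,S)\ge R+r-16$. Therefore
$$H(C\mid A,d)\ge H(C\mid d,S)-H(a\mid d,S)\ge2(R+r)-40.$$
The same bound holds for $A'$. Receiver 2 gives $H(C\mid d)\le15.1$. Substituting into (6) yields $4(R+r)-80\le15.1$, that is, $R+r\le23.775$.

Source rates can always be lowered, so this bound also holds in the closure of the zero-error region. The vanishing-error code has $R+r=23.87$.

**Eight extra bits restore zero error.** Add a node $u$ that sees $S,S'$. Add a node $v$ with no inputs and with edges to all encoders and receivers. This changes neither capacity region.

Now add the edge $u\to v$. Across it, send the element $\tau\in\mathbb F_{256}$ that minimizes the number of coordinates with $S+\tau=S'$. By averaging, that number is at most $n/256$. Run the code above with $S+\tau$ in place of $S$. It achieves $R+r=23.87$ with zero error. ∎

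## 8. Scope

The conversions to perfect privacy bound share size and rate, not running time. Theorems 1 and 4 concern infima and closures. In particular, Theorem 4 adds individual keys of vanishing rate, and Corollary 2 does not decide whether the dual of an *exactly* ideal structure is ideal. Theorem 5 does not settle the vanishing-error version of the edge-removal problem.

## References

1. V. Narayanan, J. Ravi, V. K. Mishra, B. K. Dey, N. Karamchandani, V. M. Prabhakaran. *Private index coding.* arXiv:2006.00257.
2. T. Kaced. *Almost-perfect secret sharing.* arXiv:1103.2544.
3. L. Csirmaz. *Secret sharing and duality.* arXiv:1909.13663.
4. A. Jafari, S. Khazaei. *Partial secret sharing schemes.* IACR ePrint 2020/448.
5. S. Khazaei. *General versus linear secret sharing under statistical security.* IACR ePrint 2026/1646.
6. A. Beimel, Y. Ishai. *On the power of nonlinear secret-sharing.* SIAM J. Discrete Math. 19 (2005).
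7. V. Vaikuntanathan, P. N. Vasudevan. *Secret sharing and statistical zero knowledge.* IACR ePrint 2015/281.
8. T. Kaced. *Information inequalities are not closed under polymatroid duality.* IEEE Trans. Inf. Theory 64 (2018).
9. G. Yashfe. *On the recognition problem for limits of entropy functions.* arXiv:2509.06302.
10. T. Chan, A. Grant. *On capacity regions of non-multicast networks.* ISIT 2010.
11. M. Langberg, M. Effros. *Network coding: Is zero error always possible?* arXiv:1102.3162.
12. M. Langberg, M. Effros. *Edge removal in undirected networks.* arXiv:2005.10315.
13. T. Kaced, A. Romashchenko. *Conditional information inequalities for entropic and almost entropic points.* IEEE Trans. Inf. Theory 59 (2013).
14. T. Kaced, A. Romashchenko, N. Vereshchagin. *Conditional information inequalities and combinatorial applications.* IEEE Trans. Inf. Theory 64 (2018).
15. T. Chan, A. Grant. *Dualities between entropy functions and network codes.* arXiv:0708.4328.
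16. T. H. Chan, R. W. Yeung. *On a relation between information inequalities and group theory.* IEEE Trans. Inf. Theory 48 (2002).
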